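\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
{\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}}

\title[Uniform Spectral Gaps]{Uniform Spectral Gaps for Thin Subgroups of Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected, absolutely almost simple group over $\Q$. We prove a form of super-strong approximation for $G$ that holds for arbitrary moduli, saves a power of the height, and is uniform in the generating measure. We apply it to geometrically finite subgroups of the integral spin group of a form of signature $(n,1)$, $n\ge 4$. If the critical exponent $\delta$ exceeds $n-2$, the new eigenvalues of the congruence covers of large level are separated from the bottom of the spectrum by a gap that depends only on $\delta$ and the ambient lattice. The threshold $n-2$ is sharp.
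\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G\subset \SL_d$ be a connected, simply connected, absolutely almost simple group over $\Q$ with $G(\R)$ non-compact, and let $\Lambda=G(\Q)\cap\SL_d(\Z)$. Put
$$K=\prod_p \bigl(G(\Q_p)\cap \SL_d(\Z_p)\bigr),\qquad K(q)=\{x\in K: x\equiv 1 \bmod q\},\qquad G_q=K/K(q).$$
The level of a continuous irreducible unitary representation $\pi$ of $K$ is the least $q$ such that $\pi$ is trivial on $K(q)$. For a probability measure $\nu$ on $\Lambda$ let $\pi(\nu)=\sum\nu(g)\pi(g)$. Super-strong approximation says that if $\nu$ is symmetric, $\nu(1)>0$, and the support of $\nu$ generates a Zariski dense subgroup, then $\|\pi(\nu)\|$ is bounded away from $1$ for all $\pi$ of large level. The method goes back to Bourgain and Gamburd \cite{BG1}, \cite{BG2}. Square-free levels were treated by Salehi Golsefidy and Varj\'u \cite{SV}. Arbitrary levels were treated by Bourgain and Varj\'u \cite{BV} for $\SL_d$, and by He and de Saxc\'e \cite{HS} for simple groups. In these theorems the gap depends on $\nu$.

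The main geometric example is the spin group of a rational quadratic form of signature $(n,1)$. Let $\Gamma\subset\Lambda$ be geometrically finite with critical exponent $\delta>(n-1)/2$, and let $\Gamma(q)=\Gamma\cap K(q)$. The small eigenvalues of the Laplacian on $\Gamma(q)\backslash\Hn$ are written
$$s(n-1-s),\qquad \frac{n-1}{2}<s\le\delta,$$
and we call $s$ the parameter. An analogue of Selberg's $3/16$ theorem for $\Gamma$ states that no new parameters appear in an interval $[\delta-\eta,\delta]$ at large levels.

Results of this kind come in two types. Those of the first type apply to all Zariski dense $\Gamma$, with an $\eta$ that depends on $\Gamma$. See Bourgain, Gamburd and Sarnak \cite{BGS} for $n=2$ and Sarkar \cite{Sa} for higher $n$. Those of the second type use the counting method of Sarnak and Xue \cite{SX}. They give an explicit $\eta$ depending only on $\delta$, but require $\delta$ to be close to $n-1$. For $n=2$ these are the theorems of Gamburd \cite{Ga} with $\delta>5/6$ and of Calder\'on and Magee \cite{CM} with $\delta>4/5$. In higher dimensions there is the theorem of Magee \cite{M}, where $\delta$ must be within $O(1/n)$ of $n-1$. This raises the question of the exact range in which the critical exponent alone controls the gap.

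We answer this question for $n\ge4$, by means of a uniform version of super-strong approximation valid for every $G$ as above. Let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$. We prove the following.
\begin{enumerate}
\item Let $\nu$ be supported on $\{\|g\|\le h\}$. Suppose that it acts with norm at most $h^{-\kappa}$ on $\ell^2(\Lambda/H)$ for every subgroup $H$ that is not Zariski dense. Then
$$\|\pi(\nu)\|\le h^{-\eta}$$
for every $\pi$ whose level exceeds a fixed power of $h$. Here $\eta>0$ depends only on $G$ and $\kappa$ (theorem \ref{all}). For levels in a polynomial range it is enough that $\nu$ gives mass at most $h^{-\kappa}$ to the cosets of these subgroups (theorem \ref{main}).
\item Let $n\ge4$ and $\delta_0>n-2$. A single $\eta>0$ works for all torsion-free geometrically finite $\Gamma\subset\Lambda$ with $\delta\ge\delta_0$, and for all moduli (theorem \ref{gap}).
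\item The second statement is false for $\delta_0=n-2$, even for Zariski dense groups (proposition \ref{sharp}).
\end{enumerate}

We do not compute $\eta$. The case $n=3$ is not covered. There the spin group is not absolutely almost simple, and section 2 would need a sum-product estimate over an imaginary quadratic field.

\begin{rem}
The outline of the proof is that of \cite{BG1}. The division of the modulus according to the size of its exponents, and the use of a non-split extension in lemma \ref{lift}, come from \cite{BV}. For large exponents, \cite{BV} and \cite{HS} use equidistribution of a fixed random walk on a torus. We use lemma \ref{linear} instead, which needs only the cardinality and height of a Zariski dense set. Sum-product estimates were applied to congruence layers in \cite{BG2} for prime powers, and by Tang and Zhang \cite{TZ} for general moduli. The closest earlier work is that of Zhang \cite{Z}, who proves growth and flattening theorems in $\SL_2(\Z/q\Z)$ for arbitrary $q$ under non-concentration hypotheses. Becker and Breuillard \cite{BB} prove a different kind of uniformity: a constant gap for all generating sets, modulo almost all primes. Statement (1) may be viewed as a congruence counterpart of the restricted spectral gap of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}.
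\end{rem}

The facts we need about the groups $G_q$ are collected in appendix A. Three results from additive combinatorics are quoted in appendix B.

\section{A Sum-Product Lemma for the Adjoint Representation}

Let $\g=\operatorname{Lie}(G)\cap M_d(\Z)$ and let $m$ be its rank. All constants may depend on $G$ and its embedding in $\SL_d$.

In sections 2 to 4 the parameter $h$ is large, and the moduli are at most $h^b$ for some $b\ge1$. We must distinguish the lengths of products from the losses in size. The lengths, denoted by $k$ or called bounded, may depend on $b$ and on the other fixed parameters. So may the lower bound required of $h$. The losses are powers $h^{c}$ or $h^{O(1)}$, and \emph{their exponents do not depend on $b$}.

For a set $T\subset\Z$, let $\langle T\rangle_k$ be the set of sums of at most $k$ terms, each of which is $\pm$ a product of at most $k$ elements of $T$.

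\begin{lem}\label{ring}
For $0<\gamma\le1$ there is $c=c(\gamma)$ with the following property. Let $T\subset\Z\cap[-h,h]$ with $|T|\ge h^\gamma$, and let $q\le h^b$. If $h$ is large, there is a positive integer $q_*\le h^c$ such that every multiple of $q_*$ is congruent modulo $q$ to an element of $\langle T\rangle_k$, where $k=k(\gamma,b)$.
\end{lem}
{\bf Proof.} We first find a set of density $h^{-O(1)}$ in $\Z/q\Z$. Choose $t\in T$ with $|t|\ge h^{\gamma/2}$, and let $u$ be the least power of $|t|$ that is at least $4h$. Then $u\le h^3$, so the exponent is bounded. Consider
$$x=\sum_{0\le i<\lceil b\rceil}t_iu^i,$$
where the digits $t_i$ are independent and uniform in $T$.

Let $u\le r\le q$ and $j=\lfloor\log_u r\rfloor$. Different choices of the first $j$ digits give different integers, at distance less than $u^j\le r$ from each other. So once the other digits are fixed, $x$ is uniform on a set $A\subset\Z/r\Z$ of size
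$$|T|^j\ge u^{\gamma j/3}\ge r^{\gamma/6}.$$
The same argument shows that for $r_1\mid r$ with $r_1\ge u$, every class modulo $r_1$ contains at most $r_1^{-\gamma/6}|A|$ elements of $A$.

Apply theorem \ref{bourgain} with $\gamma/7$, obtaining $\epsilon,\tau,k_0$, and put $R=u^{1/\epsilon}$. Let $y$ be a product of $k_0$ independent copies of $x$. Conditioning on the higher digits, we get
$$\bigl|\mathbb E\, e^{2\pi i\xi y/r}\bigr|\le r^{-\tau/2}\qquad\mbox{for}\quad R\le r\le q,\quad (\xi,r)=1.$$
Let $z$ be a sum of $\lceil 4/\tau\rceil$ independent copies of $y$. The squared absolute values of the Fourier coefficients of $z$ modulo $q$ add up to at most $R^2+\sum_{r\ge R}r^{-3}\le 2R^2$. By Parseval and Cauchy--Schwarz, the set $Z\subset\Z/q\Z$ of values of $z$ has density at least $1/(2R^2)$.

Now choose $r\mid q$ and a class modulo $r$ so as to maximize the relative density of $Z$ in the class, divided by $r^{1/4}$. Comparison with $r=1$ gives $r\le(2R^2)^4$. Write the part of $Z$ in this class as $z_0+rY$, with $z_0\in Z$ and $Y\subset\Z/(q/r)\Z$. By maximality, a class modulo $s\mid q/r$ contains at most $s^{-3/4}|Y|$ elements of $Y$. So for independent uniform $y,y'\in Y$ and $(\xi,s)=1$, Cauchy--Schwarz and Parseval give
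$$\bigl|\mathbb E\, e^{2\pi i\xi yy'/s}\bigr|\le s^{1/2}s^{-3/4}=s^{-1/4}.$$
For a sum of $12$ independent copies of $yy'$, the non-trivial Fourier coefficients have total absolute value at most $\sum_{s\ge2}s^{-2}<1$. This sum therefore takes every value modulo $q/r$. It follows that the sums $\sum_{i=1}^{12}(z_i-z_0)(z_i'-z_0)$ with $z_i,z_i'\in Z$ represent every multiple of $r^2$ modulo $q$. Take $q_*=r^2$.\qed

\medskip
To pass from integers to matrices we use the fact, familiar from Razmyslov's work on polynomial identities, that the Capelli polynomial absorbs traces.

\begin{lem}\label{linear}
For $\kappa>0$ there is $c=c(\kappa)$ with the following property. Let $S\subset\Lambda$ be a symmetric set containing $1$ and generating a Zariski dense subgroup. Assume that $|S|\ge h^\kappa$ and that $\|g\|\le h$ on $S$. Let $q\le h^b$, with $h$ large. Then there is a positive integer $D\le h^c$ such that every element of $D\End(\g)$ is congruent modulo $q$ to a sum of at most $k$ terms $\pm\Ad(g)$ with $g\in S^k$, where $k=k(\kappa,b)$.
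\end{lem}
{\bf Proof.} Call an endomorphism \emph{short} if it is such a sum with $k$ bounded. Put $l=m^2$. The adjoint representation is absolutely irreducible. By Burnside's theorem the spans of the sets $\Ad(S^j)$ increase strictly until they reach $\End(\g_\Q)$. So $\Ad(S^l)$ contains a basis $A_1,\dots,A_l$ of $\End(\g_\Q)$.

Consider
$$P(X_1,\dots,X_l)=\sum_{\sigma\in\Sigma_l}\operatorname{sgn}(\sigma)\,Y_0X_{\sigma(1)}Y_1X_{\sigma(2)}\cdots X_{\sigma(l)}Y_l.$$
This expression does not vanish identically on $m\times m$ matrices. Indeed, let the $X_i$ be the $l$ matrix units, and choose matrix units $Y_i$ so that only $\sigma=1$ contributes. By multilinearity we can fix $Y_i\in\{A_1,\dots,A_l\}$ with $M=P(A_1,\dots,A_l)\ne0$.

The map $P$ is alternating in $l$ variables on a space of dimension $l$. Left multiplication by a matrix $Z$ has trace $m\tr Z$ on this space. Hence
\begin{equation}\label{absorb}
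m\tr(Z)\,P(X_1,\dots,X_l)=\sum_{i=1}^lP(X_1,\dots,ZX_i,\dots,X_l).
\end{equation}
The $l$ numbers $\tr(\Ad(g)A_i)$ determine $g$ up to the finite center of $G$. So for some $i$ the set
$$T=\{m\tr(\Ad(g)A_i):g\in S\}$$
has at least $h^{\kappa/2l}$ elements. They are integers of size $h^{O(1)}$. Repeated use of (\ref{absorb}) shows that $tM$ is short for $t\in\langle T\rangle_k$ and bounded $k$. By lemma \ref{ring}, there is $q_*\le h^{O(1)}$ such that every integer multiple of $q_*M$ is congruent modulo $q$ to a short endomorphism.

The algebra $\End(\g_\Q)$ is simple, so it is spanned by the products $A_iMA_j$. Choose $l$ independent ones. They generate a sublattice of $\End(\g)$ of index $D_1\le h^{O(1)}$. Take $D=q_*D_1$.\qed

\section{Growth Modulo an Arbitrary Integer}

\begin{defn}
Let $0<\kappa\le1$. A probability measure $\nu$ on $\Lambda$ is \emph{$(h,\kappa)$-spread} if it is supported on $\{\|g\|\le h\}$ and
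$$\nu(gH)\le h^{-\kappa}$$
for all $g\in\Lambda$ and all subgroups $H\subset\Lambda$ that are not Zariski dense in $G$. The \emph{density modulo $q$} of a subset of $\Lambda$ is the size of its image in $G_q$ divided by $|G_q|$.
\end{defn}

In this section $\nu$ is $(h,\kappa)$-spread, $h$ is large, and $S$ consists of $1$, the support of $\nu$, and its inverses. Then $S$ satisfies the hypotheses of lemma \ref{linear}. The integer $N$ is the one fixed in appendix A. We often use that $|G_q|\le q^{d^2}$, and that $G_{qq'}=G_q\times G_{q'}$ for coprime $q,q'$.

We begin with square-free moduli.

\begin{lem}\label{strong}
Let $T\subset\Lambda$ generate a Zariski dense subgroup, with $\|g\|\le h$ on $T$. There is a positive integer $D\le h^{O(1)}$ such that $T$ generates $G_r$ for every square-free $r$ prime to $ND$.
\end{lem}
{\bf Proof.} We may assume that $T$ is symmetric and contains $1$. As in lemma \ref{linear}, $\Ad(T^{m^2})$ spans a sublattice of $\End(\g)$ of index $D_1\le h^{O(1)}$. Let $j_0$ be as in (A3). By (A4), there are $x,y\in T^{O(1)}$ with $[x^{j_0},y^{j_0}]\ne1$. Let $D_2$ be the absolute value of a non-zero entry of $[x^{j_0},y^{j_0}]-1$, and put $D=D_1D_2$.

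By (A3), $T$ generates $G_p$ for $p\nmid ND$. These groups are quasi-simple with pairwise non-isomorphic simple quotients, so Goursat's lemma finishes the proof.\qed

\begin{lem}\label{sqfree}
There is $c=c(\kappa)$ such that for square-free $r\le h^b$ prime to $N$, the set $S^k$ has density at least $h^{-c}$ modulo $r$, where $k=k(\kappa,b)$.
\end{lem}
{\bf Proof.} Put $\epsilon=\kappa/(2bd^2)$, so that $|G_r|^\epsilon\le h^{\kappa/2}$. Among all cosets of subgroups of $G_r$, choose $gH$ maximizing $\nu(gH)[G_r:H]^\epsilon$. The maximum is at least $1$, so $\nu(gH)\ge h^{-\kappa/2}$. We may take $g$ in the support of $\nu$.

Let $\mu$ be the law of $g^{-1}x$, where $x$ has law $\nu$ conditioned on lying in $gH$ modulo $r$. The support of $\mu$ lies in $S^2$. It generates a Zariski dense subgroup, because $\nu$ is spread. By lemma \ref{strong}, $H$ maps onto $G_{r_1}$ for some $r_1\mid r$ with $r/r_1\le h^{O(1)}$. We also remove from $r_1$ the primes excluded by theorem \ref{varju} for the parameter $\epsilon/2$. If $|G_{r_1}|\le h$ there is nothing more to prove, so assume $|G_{r_1}|>h$.

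A subgroup $H'\subset G_{r_1}$ has a preimage of the same index in $H$. By maximality,
$$\mu(xH')\le[G_{r_1}:H']^{-\epsilon}\qquad\mbox{for all }x\in G_{r_1}.$$
The convolution powers of $\mu$ satisfy the same inequalities. In particular their $\ell^2$ norms on $G_{r_1}$ are at most $|G_{r_1}|^{-\epsilon/2}$. By theorem \ref{varju}, each squaring lowers the norm by a fixed power of $|G_{r_1}|$, until it is at most $|G_{r_1}|^{-1/2+\epsilon/2}$. This takes a bounded number of steps. The support then has density at least $|G_{r_1}|^{-\epsilon}\ge h^{-1}$ modulo $r_1$, hence at least $h^{-O(1)}$ modulo $r$.\qed

\begin{lem}\label{dense}
Let $r$ be square-free and prime to $N$, and let $Y\subset G_r$ have density $\rho>0$. There is $t\mid r$ with $t\le\rho^{-4}$ such that $(Y^{-1}Y)^{20}$ maps onto $G_{r/t}$.
\end{lem}
{\bf Proof.} Choose $t\mid r$ and a fiber of $G_r\to G_t$ so as to maximize the relative density of $Y$ in the fiber, divided by $t^{1/4}$. Then $t\le\rho^{-4}$. Take $y_0\in Y$ in this fiber, and let $\omega$ be the uniform measure on $y_0^{-1}Y\cap G_{r/t}$.

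For $s\mid r/t$, maximality shows that the image of $\omega$ in $G_s$ is at most $s^{1/4}$ times the uniform measure. By Parseval,
$$\sum_{\pi\in\widehat{G_s}}\dim\pi\;\|\pi(\omega)\|_{HS}^2\le s^{1/4}.$$
If $\pi$ has level $s$ then $\dim\pi\ge s^{1/2}$ by (A1), so $\|\pi(\omega)\|\le s^{-1/8}$. By Fourier inversion, $|G_{r/t}|\,\omega^{*20}$ differs from $1$ at every point by at most
$$\sum_{s\ge2}s^{-18/8}s^{1/4}<1.$$
So $\omega^{*20}$ has full support.\qed

\medskip
The next lemma passes from a square-free modulus to its bounded powers.

\begin{lem}\label{lift}
Let $r\le h^b$ be square-free and prime to $N$. Let $B\subset\Lambda$ be a symmetric set containing $1$ that maps onto $G_r$. There is $r'\mid r$ with $r/r'\le h$ such that, for each $L$, the set $B^k$ maps onto $G_{r'^L}$, where $k=k(b,L)$.
\end{lem}
{\bf Proof.} Choose a section $\psi:G_r\to B$. For independent uniform $x,y\in G_r$ put
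$$w=\psi(x)\psi(y)\psi(xy)^{-1}\in B^3\cap K(r).$$
We claim that for each $p\mid r$, the probability $\epsilon$ that $w\notin K(p^2)$ is at least $1/6$.

Suppose that $\epsilon<1/6$. We use the majority argument from homomorphism testing \cite{BCLR}. Let $f$ be $\psi$ reduced modulo $p^2$. For fixed $x$ and random $y,z$, both $f(xy)^{-1}f(xz)$ and $f(y)^{-1}f(z)$ equal $f(y^{-1}z)$ with probability at least $1-2\epsilon$. In that case $f(xy)f(y)^{-1}=f(xz)f(z)^{-1}$. So $f(xy)f(y)^{-1}$ takes one value $\phi(x)$ with probability at least $1-2\epsilon$. Since $6\epsilon<1$, some $y$ gives
$$\phi(xx')=f(xx'y)f(x'y)^{-1}\cdot f(x'y)f(y)^{-1}=\phi(x)\phi(x').$$
Also $\phi=f$ on a proportion at least $1-2\epsilon>1/2$ of $G_r$. So the homomorphism $\phi:G_r\to G_{p^2}$ lifts the projection to $G_p$. Its restriction to the factor $G_p$ contradicts lemma \ref{split}. This proves the claim.

Take $j$ independent samples $w_1,\dots,w_j$, where $(5/6)^jb\le1$. Call $p\mid r$ bad if all the $w_i$ lie in $K(p^2)$. The expected sum of $\log p$ over the bad primes is at most $\log h$. Fix samples for which the product of the bad primes is at most $h$, and let $r'$ be the product of the other primes dividing $r$.

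Let $p\mid r'$ and $0\ne X\in\g/p\g$. By (A1) and (A2), some $u\in G_p$ of order $p$ moves $X$. Write $\Ad(u)=1+U$, and let $i\ge1$ be maximal with $U^iX\ne0$. Then
$$(\Ad(u^t)-1)U^{i-1}X=t\,U^iX\qquad(t\in\Z).$$
By irreducibility, $m$ conjugates of the line through $U^iX$ span $\g/p\g$. So every element of $\g/p\g$ is a sum of $m2^m$ differences $\Ad(a)X-\Ad(a')X$ with $a,a'\in G_p$.

Apply this at each $p\mid r'$ to one of the $w_i$ that is non-trivial modulo $p^2$. For the other $w_i$ take $a=a'$ at that prime. Since $B$ maps onto $G_r$, the conjugating elements can be prescribed at all primes at once. By lemma \ref{layer}, a bounded power of $B$ contains representatives of all of $K(r')/K(r'^2)$. Finally,
$$[1+r'X,\,1+r'^aY]\equiv 1+r'^{a+1}[X,Y]\pmod{r'^{a+2}},$$
and by (A2) every element of $\g/r'\g$ is a sum of $m$ brackets. So we obtain the layers $K(r'^a)/K(r'^{a+1})$ for $a<L$ one after another.\qed

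\medskip
We now treat high powers of a small modulus. It is essential that the loss does not depend on the power.

\begin{lem}\label{power}
For each $J\ge1$ there is $F=F(\kappa,J)$ with the following property. For $r\le h^J$ and $L\ge1$, the set $S^k$ has density at least $h^{-F}$ modulo $r^L$. Here $k$ and the lower bound on $h$ depend on $\kappa,J,L$.
\end{lem}
{\bf Proof.} Let $D\le h^c$ be given by lemma \ref{linear} for the modulus $r^L$. Let $\mathcal P$ be the set of primes $p\mid r$ with $2v_p(Dr)\le v_p(r^L)$. Let $E$ and $q$ be the parts of $Dr$ and $r^L$ composed of primes in $\mathcal P$. Then
$$r^L/q\le(Dr)^2,\qquad E^2\mid q,\qquad q\mid E^L.$$
We may assume that $\mathcal P$ is non-empty. Every element of $E\End(\g)$ is congruent modulo $E^2$ to a bounded sum of terms $\pm\Ad(g)$ with $g$ in a bounded power of $S$.

Apply lemma \ref{sqfree} to an auxiliary prime whose size is a large fixed power of $h$. This gives $k_1=k_1(\kappa,J)$ with
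$$|S^{k_1}|>h^{3(c+J)d^2}\ge|G_{E^3}|.$$
So there is $x\in S^{2k_1}$ with $x\ne1$ and $x\equiv1\bmod E^3$. Let $t$ be the largest integer composed of primes in $\mathcal P$ such that $x\equiv1\bmod t$. Then $E^3\mid t$ and $t\le2h^{2k_1}$. Put $t_j=tE^j$. By lemma \ref{layer},
$$K(t_j)/K(t_{j+2})\cong\g/E^2\g,$$
and $E\g/E^2\g$ corresponds to $K(t_{j+1})/K(t_{j+2})$.

Suppose that a bounded power of $S$ contains some $x_j\in K(t_j)$ whose image $X_j\in\g/E^2\g$ is non-zero modulo every $p\in\mathcal P$. For $j=0$ we can take $x_0=x$. Then $E\End(\g)X_j=E\g/E^2\g$. So bounded products of conjugates of $x_j^{\pm1}$ represent every element of $K(t_{j+1})/K(t_{j+2})$. Among them is a suitable $x_{j+1}$, namely one whose image is $E$ times a primitive vector of $\g$.

After $L$ steps, a bounded power of $S$ represents all of $K(t_1)/K(t_{L+1})$. Since $q\mid t_{L+1}$, its density modulo $q$ is at least $t_1^{-d^2}$. Its density modulo $r^L$ is then at least $(t_1D^2r^2)^{-d^2}$. This is at least $h^{-F}$, with $F$ depending only on $\kappa$ and $J$.\qed

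\begin{prop}\label{growth}
For $\kappa,\sigma>0$ there is $a=a(\kappa,\sigma)\ge1$ such that for $h^a\le q\le h^b$, the set $S^k$ has density at least $q^{-\sigma}$ modulo $q$. Here $k$ and the lower bound on $h$ depend only on $\kappa,\sigma,b$.
\end{prop}
{\bf Proof.} Write $q=h^\beta=\prod p^{n_p}$ and put $L=\lceil b\rceil$. Let $I\ge2$ be an integer, to be chosen in terms of $\kappa$ and $\sigma$. The intervals $(\beta/IJ,\beta/J]$ for $J=1,I,\dots,I^{I-1}$ are disjoint. So for one such $J$ we have
$$q=q_1q_2q_3,\qquad q_2\le q^{1/I},$$
where $q_1$, $q_2$, $q_3$ collect the prime powers with $n_p\le\beta/IJ$, with $\beta/IJ<n_p\le\beta/J$, and with $n_p>\beta/J$, respectively. Put
$$r_0=\prod_{p\mid q_3}p^{\lceil n_pJ/\beta\rceil}.$$
Then $r_0\le q^{2J/\beta}=h^{2J}$ and $q_3\mid r_0^L$. By lemma \ref{power}, a bounded power $S'$ of $S$ has density at least $h^{-F}$ modulo $q_3$, where $F=F(\kappa,2I^I)$.

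Next we construct a set that is trivial modulo $q_3$ and large modulo $q_1$. Let $r$ be the product of the primes that divide $q_1$ but not $N$. Take the power of $S$ given by lemma \ref{sqfree}, and divide it into classes modulo $r_0$. One class $Y$ has density at least $h^{-O(J)}$ modulo $r$. By lemma \ref{dense}, the set
$$B_0=(Y^{-1}Y)^{20}\subset K(r_0)$$
maps onto $G_{r_1}$, where $r/r_1\le h^{O(J)}$.

Let $B_{i+1}$ be the set of products of $d^2+2$ commutators of elements of $B_i$. By lemma \ref{width}, every $B_i$ maps onto $G_{r_1}$. Since $[K(t),K(t)]\subset K(t^2)$, we have $B_L\subset K(q_3)$. By lemma \ref{lift}, a bounded power $B$ of $B_L$ maps onto $G_{r_2^L}$, where $r_1/r_2\le h$.

Let $q'$ be the part of $q_1$ composed of primes dividing $r_2$. Then $q'\mid r_2^L$, and
$$q_1/q'\le\bigl(Nh^{O(J)}\bigr)^{\beta/IJ}\le q^{O(1/I)}.$$
The set $B$ is trivial modulo $q_3$ and maps onto $G_{q'}$. So $BS'$ has density at least $h^{-F}$ modulo $q'q_3$, and at least $h^{-F}q^{-O(1/I)}$ modulo $q$. The implied constant depends only on $\kappa$. Choose $I$ so that the last factor is at least $q^{-\sigma/2}$, and then take $a\ge2F/\sigma$.\qed

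\section{The Uniform Spectral Gap}

We write $\tilde\nu(g)=\nu(g^{-1})$.

\begin{thm}\label{main}
For $0<\kappa\le1$ there is $a\ge1$ such that for every $b\ge a$ there are $\eta>0$ and $h_0$ with the following property. If $h\ge h_0$, if $\nu$ is $(h,\kappa)$-spread, and if $\pi$ is irreducible of level $q\in[h^a,h^b]$, then
$$\|\pi(\nu)\|\le h^{-\eta}.$$
\end{thm}
{\bf Proof.} The measure $\tilde\nu*\nu$ is $(h^2,\kappa/2)$-spread, and $\|\pi(\tilde\nu*\nu)\|=\|\pi(\nu)\|^2$. So it is enough to treat symmetric $\nu$. Let $a_0$ and $k$ be given by proposition \ref{growth} for $\kappa/4$, $\sigma=1/12$ and $b$, and put $a=2a_0$. With $C$ as in theorem \ref{bsg}, choose $\theta>0$ such that $C\theta\le\kappa/2$ and $2Ck\theta\le1/12$.

Let $\mu_j$ be the image of $\nu^{*2^j}$ in $G_q$. Since $q^{-d^2/2}\le\|\mu_j\|_2\le1$, there is $j\le bd^2/\theta$ with
$$\|\mu_j*\mu_j\|_2\ge h^{-\theta}\|\mu_j\|_2.$$
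Theorem \ref{bsg} gives a symmetric set $A\subset G_q$ and an element $x$ with
$$|A^{2k}|\le h^{2Ck\theta}\|\mu_j\|_2^{-2},\qquad \mu_j(xA)\ge h^{-\kappa/2}.$$
The measure $\mu_j$ is an average of left translates of $\nu$. So $\nu(yA)\ge h^{-\kappa/2}$ for some $y\in G_q$.

Condition $\nu$ on lying in $yA$ modulo $q$, and translate on the left by the inverse of a point of the new support. The resulting measure is $(h^2,\kappa/4)$-spread, and its support reduces into $A^2$. By proposition \ref{growth}, $|A^{2k}|\ge q^{-1/12}|G_q|$. Therefore
$$|G_q|\,\|\mu_j\|_2^2\le q^{1/12}h^{2Ck\theta}\le q^{1/6}.$$
Since $\pi(\nu)$ is self-adjoint, Parseval bounds the left side from below by $\dim\pi\,\|\pi(\nu)\|^{2^{j+1}}$. By lemma \ref{dim}, $\dim\pi\ge q^{1/4}$ for large $q$. Thus $\|\pi(\nu)\|^{2^{j+1}}\le q^{-1/12}\le h^{-1/12}$, and $j$ is bounded.\qed

\begin{thm}\label{all}
For $0<\kappa\le1$ there are $\eta>0$ and $a'$ with the following property. Let $h\ge2$, and let $\nu$ be a probability measure on $\{g\in\Lambda:\|g\|\le h\}$. Assume that $\nu$ acts with norm at most $h^{-\kappa}$ on $\ell^2(\Lambda/H)$ for every subgroup $H$ that is not Zariski dense. Then $\|\pi(\nu)\|\le h^{-\eta}$ for every irreducible $\pi$ of level at least $h^{a'}$.
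\end{thm}
{\bf Proof.} Take $a$ from theorem \ref{main}, and take $\eta,h_0$ for $b=2a$. Choose $a'\ge2a$ with $2^{a'}\ge h_0^{2a}$. Let $q\ge h^{a'}$ be the level, and let $j\ge1$ be maximal with $h^{2ja}\le q$. Then $h_1=h^{2j}$ satisfies $h_1^a\le q\le h_1^{2a}$, so $h_1\ge h_0$.

The mass that $\mu=(\tilde\nu*\nu)^{*j}$ gives to $gH$ is a matrix coefficient of $\mu$ on $\ell^2(\Lambda/H)$. So $\mu$ is $(h_1,\kappa)$-spread. Theorem \ref{main} gives $\|\pi(\nu)\|^{2j}=\|\pi(\mu)\|\le h^{-2j\eta}$.\qed

\section{Eigenvalues of the Congruence Covers}

Now let $G$ be the spin group of a rational quadratic form $Q$ of signature $(n,1)$ with $n\ge4$. It is absolutely almost simple, and $n-2>(n-1)/2$. Fix $o\in\Hn$, and write $d(\cdot,\cdot)$ for the hyperbolic distance.

We recall some spectral theory. Let $\Gamma$ be geometrically finite and torsion-free with critical exponent $\delta>(n-1)/2$. By Lax and Phillips \cite{LP}, the spectrum of $\Gamma\backslash\Hn$ below $(n-1)^2/4$ consists of finitely many eigenvalues of finite multiplicity, and
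\begin{equation}\label{count}
\#\{\gamma\in\Gamma:d(o,\gamma o)\le R\}=e^{(\delta+o(1))R}.
\end{equation}
Integration over balls of radius $R$ is a function $A_R$ of the Laplacian. At the spectral point $s(n-1-s)$ its value is
$$k_R(s)=\int_{d(o,w)\le R}e^{-s\,\mathsf b(w)}\,dw,$$
where $\mathsf b$ is any Busemann function vanishing at $o$. For real $s$ this is positive, convex, and symmetric about $(n-1)/2$. The standard asymptotics of spherical functions give
\begin{equation}\label{sph}
k_R(s)\asymp e^{sR}\qquad\mbox{uniformly for}\quad n-2\le s\le n-1,\quad R\ge1.
\end{equation}
In particular $|k_R(s)|\le k_R(n-2)\ll e^{(n-2)R}$ on the line $\operatorname{Re}s=(n-1)/2$.

\begin{lem}\label{schur}
Let $n-2<s\le n-1$, and let $H\subset\Lambda$ be a subgroup that is not Zariski dense. For $R\ge1$, the indicator function of $\Lambda_R=\{\gamma\in\Lambda:d(o,\gamma o)\le R\}$ acts on $\ell^2(\Lambda/H)$ with norm at most $Ce^{sR}$, where $C$ is independent of $H$ and $R$.
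\end{lem}
{\bf Proof.} A proper connected closed subgroup of $G(\R)$ fixes a point of $\Hn\cup\partial\Hn$ or preserves a proper totally geodesic subspace \cite{CG}. So a finite index subgroup of $H$ is elementary or acts discretely on such a subspace. In either case the critical exponent of $H$ is at most $n-2$. Hence
$$f(gH)=\sum_{x\in gH}e^{-s\,d(o,xo)}$$
is a finite positive function on $\Lambda/H$.

Given $z\in\Hn$, let $\mathsf b$ be the Busemann function of a ray from $o$ through $z$. Then $d(z,w)\ge d(z,o)+\mathsf b(w)$ for all $w$. Since $\Lambda$ is discrete, (\ref{sph}) gives
$$\sum_{\gamma\in\Lambda_R}e^{-s\,d(z,\gamma o)}\ll\int_{d(o,w)\le R+1}e^{-s\,d(z,w)}\,dw\ll e^{sR}e^{-s\,d(z,o)}.$$
Summing over $z=xo$ with $x\in gH$, we get $\sum_{\gamma\in\Lambda_R}f(\gamma^{-1}gH)\le Ce^{sR}f(gH)$. The set $\Lambda_R$ is symmetric, so the lemma follows from Schur's test.\qed

\medskip
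For a representation $\pi$ of $K$, let $L^2(\Gamma,\pi)$ be the space of vector valued functions $\phi$ on $\Hn$ with $\phi(\gamma z)=\pi(\gamma)\phi(z)$ for $\gamma\in\Gamma$ and $|\phi|\in L^2(\Gamma\backslash\Hn)$.

\begin{lem}\label{mass}
Let $(n-1)/2<s_1\le n-1$. There are a compact set $\mathcal C\subset\Gamma\backslash\Hn$ and $c>0$, independent of $\pi$, such that $\int_{\mathcal C}|\phi|^2\ge c$ for every unit eigenfunction $\phi\in L^2(\Gamma,\pi)$ with parameter $s\ge s_1$.
\end{lem}
{\bf Proof.} Put $\lambda_1=s_1(n-1-s_1)$ and $\lambda_2=(n-1)^2/4$. The scalar function $|\phi|$ has norm $1$ and Dirichlet energy at most $\lambda_1$. Let $V\subset L^2(\Gamma\backslash\Hn)$ be the span of the eigenfunctions below $\lambda_2$. The projection of $|\phi|$ to $V$ has norm at least $c_1=(1-\lambda_1/\lambda_2)^{1/2}>0$. Since $V$ is finite dimensional, we can choose $\mathcal C$ so that every unit vector of $V$ has norm at most $c_1/2$ outside $\mathcal C$. Then $\phi$ has norm at least $c_1/2$ on $\mathcal C$.\qed

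\begin{thm}\label{gap}
Let $n\ge4$ and $n-2<\delta_0\le n-1$. There is $\eta=\eta(G,\delta_0)>0$ with the following property. Let $\Gamma\subset\Lambda$ be torsion-free and geometrically finite with critical exponent $\delta\ge\delta_0$. Then there is an integer $q_0=q_0(\Gamma)$ such that, for every $q\ge1$, every $L^2$ eigenfunction on $\Gamma(q)\backslash\Hn$ with parameter $s\ge\delta-\eta$ is invariant under $\Gamma(q_0)$.
\end{thm}
{\bf Proof.} Put $s_1=(n-2+\delta_0)/2$. Take $\mathcal C$ from lemma \ref{mass}, and let $\Omega\subset\Hn$ be a bounded measurable set mapping bijectively onto $\mathcal C$. For $z,w\in\Omega$ let
$$B_R(z,w)=\{\gamma\in\Gamma:d(z,\gamma w)\le R\},$$
and let $\nu$ be the uniform measure on this set. In what follows $R$ is large in terms of $\Gamma$, and all estimates are uniform in $z$ and $w$.

There is $c_0$, depending only on $G$, such that $\nu$ is supported on $\|\gamma\|\le h:=e^{c_0R}$. By (\ref{count}) and lemma \ref{schur}, its norm on $\ell^2(\Lambda/H)$ is at most
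$$e^{(s_1-\delta+o(1))R}\le e^{-(\delta_0-s_1)R/2}$$
for every $H$ that is not Zariski dense. So theorem \ref{all} applies with a $\kappa$ that depends only on $G$ and $\delta_0$. It gives $\eta=\eta(G,\delta_0)>0$ with $\|\pi(\nu)\|\le e^{-3\eta R}$ for all $\pi$ of level at least $h^{a'}$. We may assume that $\eta\le\delta_0-s_1$. By (\ref{count}) again, for these $\pi$,
\begin{equation}\label{kernel}
\Bigl\|\sum_{\gamma\in B_R(z,w)}\pi(\gamma)\Bigr\|\le e^{(\delta-2\eta)R}.
\end{equation}

Suppose that such a $\pi$ has a unit eigenfunction $\phi\in L^2(\Gamma,\pi)$ with parameter $s\ge\delta-\eta\ge s_1$. Put $f=1_{\mathcal C}\,\phi$. Unfolding and using (\ref{kernel}), we get
$$\langle A_Rf,f\rangle=\int_\Omega\int_\Omega\Bigl\langle\sum_{\gamma\in B_R(z,w)}\pi(\gamma)f(w),\,f(z)\Bigr\rangle\,dw\,dz\le\operatorname{vol}(\Omega)\,e^{(\delta-2\eta)R}.$$
On the other hand $\langle f,\phi\rangle\ge c$ by lemma \ref{mass}. The function $k_R$ is positive for real $s$, and is $O(e^{(n-2)R})$ on the rest of the spectrum. So the spectral theorem and (\ref{sph}) give
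$$\langle A_Rf,f\rangle\ge c'e^{(\delta-\eta)R}-Ce^{(n-2)R},$$
with $c',C>0$ independent of $\pi$, $\phi$ and $R$. Since $\delta-\eta>n-2$, the two bounds are incompatible for large $R=R(\Gamma)$. Fix such an $R$, and put $q_1=\lceil h^{a'}\rceil$. We have shown that only representations of level less than $q_1$ carry parameters $s\ge\delta-\eta$.

Finally let $u$ be an eigenfunction on $\Gamma(q)\backslash\Hn$ with such a parameter. Let $(e_x)$ be the standard basis of $\ell^2(G_q)$. The function
$$\Phi(z)=\sum_{\gamma\in\Gamma/\Gamma(q)}u(\gamma^{-1}z)\,e_\gamma$$
is an eigenfunction in $L^2(\Gamma,\ell^2(G_q))$. Its components of level at least $q_1$ vanish. So $\Phi$, and with it $u=\langle\Phi,e_1\rangle$, is invariant under $\Gamma(q_0)$ for $q_0=q_1!$.\qed

\medskip
The dependence on $\delta_0$ degenerates exactly at $n-2$.

\begin{prop}\label{sharp}
There are torsion-free, geometrically finite, Zariski dense groups $\Gamma_j\subset\Lambda$ with critical exponents $\delta_j>n-2$ and $\delta_j\to n-2$, such that the conclusion of theorem \ref{gap} fails for $\Gamma_j$ whenever $\eta>\delta_j-(n-2)$.
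\end{prop}
{\bf Proof.} The group $\Lambda'=\Lambda\cap K(3)$ is torsion-free. Let $H$ be the stabilizer in $\Lambda'$ of a rational vector $v$ with $Q(v)>0$. It is a lattice in $\mathrm{Spin}(n-1,1)$. So its critical exponent is $n-2$, and its Poincar\'e series diverges there.

Choose a small closed half-space $U$ at a point of the domain of discontinuity of $H$. We require that it misses $Ho$ and its own translates by non-trivial elements of $H$, also at infinity. Choose a half-space $U'$ whose closure in $\Hn\cup\partial\Hn$ lies in the interior of the closure of $U$. Let $g\in\Lambda'$ be loxodromic with both fixed points in the interior of the ideal boundary of $U'$. For large $j$, all non-trivial powers of $g^j$ map the complement of $U$ into $U'$. By the Klein combination theorem,
$$\Gamma_j=\langle H,g^j\rangle=H*\langle g^j\rangle$$
is geometrically finite.

Every geodesic from $U'$ to the complement of $U$ passes within a bounded distance of $o$. So the displacement of $o$ by an alternating product is the sum of the displacements by its factors, up to a constant per factor that is independent of $j$. Let $P_H$ and $P_j$ be the Poincar\'e series of the two free factors, without the identity term. The Poincar\'e series of $\Gamma_j$ diverges if $P_H(s)P_j(s)\ge1$, and converges if this product is small enough. Now $P_H(s)\to\infty$ as $s\downarrow n-2$, and $P_j(s)\to0$ as $j\to\infty$. Hence $\delta_j>n-2$ and $\delta_j\to n-2$. By the proof of lemma \ref{schur}, $\Gamma_j$ is Zariski dense.

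Write $\Gamma=\Gamma_j$, and let $(n-1)/2<s<n-2$. Suppose that all eigenfunctions with parameter at least $s$, at all levels, are invariant under $\Gamma(q_0)$. By \cite{Su}, the bottom of the spectrum of $H\backslash\Hn$ has parameter $n-2$. So this manifold has a smooth compactly supported unit function $f$ with energy less than $s(n-1-s)$.

Let $q$ tend to infinity through the factorials. The groups $H\Gamma(q)$ decrease to $H$, because $H$ is cut out of $\Gamma$ by polynomial equations over $\Q$. So for large $q$ the support of $f$ embeds in $X_q=H\Gamma(q)\backslash\Hn$. Let $V_q\subset L^2(X_q)$ be the span of the eigenfunctions with parameter at least $s$. The energy bound shows that the projection of $f$ to $V_q$ has norm bounded away from $0$.

By assumption, $V_q$ is pulled back from the finite dimensional space $V_{q_0}$. The degree of $X_q\to X_{q_0}$ tends to infinity, since $H$ has infinite index in $\Gamma$. So the unit vectors of $V_q$ tend to $0$ uniformly on compact subsets of $\Hn$. This is a contradiction.\qed

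\appendix
\section{Congruence Quotients}

We fix integers $N$ and $j_0$, depending only on $G$, such that every prime $p\nmid N$ exceeds $2d$ and satisfies (A1) to (A3).
\begin{enumerate}
\item[(A1)] The group $G_p$ is the group of $\mathbb F_p$-points of a simply connected, absolutely almost simple group. It is quasi-simple and generated by elements of order $p$. The simple quotients for different $p$ are not isomorphic. Every non-trivial irreducible representation has dimension at least $p^{1/2}$ \cite{LS}.
\item[(A2)] The Lie algebra $\g/p\g$ is perfect, and it is a non-trivial irreducible $G_p$-module.
\item[(A3)] A proper subgroup of $G_p$ is reducible on $\g/p\g$ or satisfies the law $[x^{j_0},y^{j_0}]=1$.
\end{enumerate}
The last property follows from Nori's theorems B and C in \cite{N}. If an irreducible subgroup contains elements of order $p$, their logarithms span $\g/p\g$, and the subgroup is $G_p$. Otherwise it has an abelian normal subgroup of bounded index.

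We also use escape from subvarieties (\cite{EMO}, \cite[\S3]{BGT}), in the following form.
\begin{enumerate}
\item[(A4)] For each proper closed subvariety $V\subset G\times G$ there is $k$ such that $T^k\times T^k\not\subset V$ for every symmetric set $T\ni1$ that generates a Zariski dense subgroup of $G$.
\end{enumerate}

\begin{lem}\label{layer}
Let $s\mid t$. If $t$ is even, assume also that $4\mid t$ and $2s\mid t$. Then $x\mapsto(x-1)/t$ induces a $K$-equivariant isomorphism $K(t)/K(ts)\cong\g/s\g$.
\end{lem}
{\bf Proof.} We work at one prime $p\mid t$, with $a=v_p(t)$. The exponential and logarithm are inverse bijections between $p^aM_d(\Z_p)$ and $1+p^aM_d(\Z_p)$. For $X$ in the first set, $\exp X$ lies in $G$ if and only if $X$ lies in the Lie algebra. To see this, restrict the equations of $G$ to the analytic curve $\exp(zX)$, $z\in\Z_p$. Finally, $\exp X\equiv1+X$ modulo $p^{2a}$ for odd $p$, and modulo $2^{2a-1}$ for $p=2$.\qed

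\begin{lem}\label{split}
For $p\nmid N$, the map $G_{p^2}\to G_p$ has no homomorphic section.
\end{lem}
{\bf Proof.} Let $1+X$ be any lift of an element of order $p$. Then $X^d\equiv0\bmod p$, so $X^p\equiv0\bmod p^2$. By the binomial formula, $(1+X)^p\equiv1+pXW\bmod p^2$, where $W$ is unipotent modulo $p$. Since $X\not\equiv0\bmod p$, the lift does not have order $p$.\qed

\begin{lem}\label{width}
For square-free $r$ prime to $N$, every element of $G_r$ is a product of $d^2+2$ commutators.
\end{lem}
{\bf Proof.} We may assume that $r=p$. By the formula of Frobenius, the number of ways to write $g$ as a product of $k$ commutators is a positive multiple of $\sum_\chi\chi(g)\chi(1)^{1-2k}$. By (A1), the non-trivial characters contribute at most $p^{d^2}p^{1-k}$. This is less than $1$ for $k=d^2+2$.\qed

\begin{lem}\label{dim}
An irreducible representation of $K$ of level $q$ has dimension $\gg q^{1/3}$.
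\end{lem}
{\bf Proof.} The representation is a tensor product over the primes. So it is enough to treat level $p^e$, with implied constant $1$ when $p\nmid N$. For $p\mid N$ we may assume that $e$ is large. For $p\nmid N$ and $e=1$ we use (A1).

In the remaining cases put $f=\lfloor e/2\rfloor$, or $f=\lfloor e/2\rfloor-1$ if $p=2$. The restriction to $K(p^{e-f})/K(p^e)\cong\g/p^f\g$ contains a character given by a linear form $\xi$ that is non-zero modulo $p$. The dimension is at least the size of the orbit of $\xi$ modulo $p^f$.

Since $[\g,\g]$ has finite index in $\g$, there is $Y\in\g$ such that $\xi\circ\operatorname{ad}Y$ has valuation $v=O(1)$, with $v=0$ for $p\nmid N$. For $z\in2p\Z_p$, the form $\exp(zY)\xi-\xi$ has valuation $v_p(z)+v$. So the orbit of $\xi$ under these elements has at least $p^{f-v_p(2p)-v}$ points, all congruent modulo $p$. This suffices for $p\mid N$. For $p\nmid N$, the orbit of $\xi$ modulo $p$ has at least $p$ points by (A1) and (A2). The full orbit then has at least $p^f\ge p^{e/3}$ points.\qed

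\section{Results from Additive Combinatorics}

The first result is Bourgain's multilinear estimate for an arbitrary modulus \cite{B}. We quote it as stated in \cite[Lemma 1]{BGa}.

\begin{thm}\label{bourgain}
For $\gamma>0$ there are $\epsilon,\tau\in(0,1)$, an integer $k_0$ and a constant $C$ with the following property. Let $A_1,\dots,A_{k_0}\subset\Z/r\Z$ with $|A_i|>r^\gamma$. Assume that for every $r_1\mid r$ with $r_1>r^\epsilon$, each class modulo $r_1$ contains fewer than $r_1^{-\gamma}|A_i|$ elements of $A_i$. Then for $(\xi,r)=1$,
$$\Bigl|\sum_{x_i\in A_i}e^{2\pi i\xi x_1\cdots x_{k_0}/r}\Bigr|<Cr^{-\tau}|A_1|\cdots|A_{k_0}|.$$
\end{thm}

The second is Varj\'u's flattening theorem \cite[Theorem 3]{V}. Its hypotheses on the group are verified for $G_r$ in \cite[\S4]{SV}, using the product theorem of \cite{BGT} and \cite{PS}. Norms are taken with respect to counting measure.

\begin{thm}\label{varju}
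For $\epsilon>0$ there are $\theta,C>0$ with the following property. Let $r$ be square-free, with all prime factors larger than $C$. Let $\mu$ be a probability measure on $G_r$ with $\|\mu\|_2>|G_r|^{-1/2+\epsilon}$, and with $\mu(gH)<[G_r:H]^{-\epsilon}$ for all cosets of proper subgroups. Then
$$\|\mu*\mu\|_2\le C\|\mu\|_2^{1+\theta}.$$
\end{thm}

The third is the weighted non-commutative Balog--Szemer\'edi--Gowers theorem \cite[\S1.4]{T}. The set $A$ below is the approximate subgroup that it provides.

\begin{thm}\label{bsg}
There is an absolute constant $C$ with the following property. Let $\mu$ be a symmetric probability measure on a finite group, let $M\ge2$, and assume that $\|\mu*\mu\|_2\ge M^{-1}\|\mu\|_2$. Then there are a symmetric set $A\ni1$ and an element $x$ such that
$$\mu(xA)\ge M^{-C}\qquad\mbox{and}\qquad|A^k|\le M^{Ck}\|\mu\|_2^{-2}\quad\mbox{for all }k\ge1.$$
\end{thm}

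\end{document}
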